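# Kerzman's question on Hölder estimates for $\bar\partial$ on smooth Reinhardt domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb C^n$ be a smoothly bounded pseudoconvex Reinhardt domain. We prove that $\bar\partial u=f$ has a Hölder continuous solution for every bounded $\bar\partial$-closed $(0,1)$-form $f$ if and only if $\Omega$ is of finite type. The supremum of the attainable Hölder exponents equals the blow-up exponent of the Kobayashi metric. Without any type assumption, we obtain a solution that grows more slowly than every negative power of the boundary distance. The canonical solution, however, can be unbounded even when $\Omega$ is real algebraic.

## 1. Introduction

Let $\Omega$ be a bounded pseudoconvex domain in $\mathbb C^n$, $n\ge2$, and let $f$ be a $\bar\partial$-closed $(0,1)$-form with bounded coefficients. Hörmander's theorem [H1] solves $\bar\partial u=f$ in $L^2(\Omega)$. On smooth strictly pseudoconvex domains, Kerzman [Ke] found Hölder continuous solutions, and he asked whether
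$$\|u\|_{C^\gamma}\le C\|f\|_{L^\infty}\quad\text{for some }\gamma>0\tag{1.1}$$
can be achieved on the polydisc. It cannot, but the sup-norm estimate does hold there. Li [Li] and Yuan [Yu] proved this for the canonical solution on products of planar domains.

For smooth boundaries, the natural hypothesis for (1.1) is finite type in the sense of D'Angelo. Without it even bounded solutions may fail to exist (Sibony [Si]). Finite type is sufficient in the following cases:

- complex ellipsoids (Range [Ra]);
- domains in $\mathbb C^2$ (Fefferman and Kohn [FK]);
- domains with diagonalizable Levi form (Fefferman, Kohn and Machedon [FKM]);
- convex domains (Diederich, Fischer and Fornæss [DFF]; Cumenge [Cu]).

For sup-norm estimates on further classes, see [FLZ] and [GSS]. Recently Du [Du] showed that finite type alone does not imply bounded solvability, so some additional structure is necessary.

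We show that the symmetry of the polydisc is enough. A domain is *Reinhardt* if it is invariant under rotation of each coordinate. Near the coordinate hyperplanes, such a domain need not be convexifiable. An example is the bounded version of Herbort's domain [He],
$$|z_1|^6+|z_2|^6+|z_1z_2|^2+|z_3|^2<1.\tag{1.2}$$

Let $\delta(z)=\operatorname{dist}(z,\partial\Omega)$, let $\mathbb D$ be the unit disc, and put
$$R(t)=\sup\{|g'(0)|:\ g:\mathbb D\to\Omega\text{ holomorphic},\ \delta(g(0))\le t\},\qquad \kappa(\Omega)=\liminf_{t\to0}\frac{\log R(t)}{\log t}.$$
Thus $\kappa(\Omega)\in[0,1]$ is the supremum of the exponents $\beta$ for which the Kobayashi metric dominates a multiple of $\delta^{-\beta}$ times the Euclidean metric.

**Theorem 1.1.** *Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex Reinhardt domain with $C^\infty$ boundary. There is a linear operator $S$ on the bounded $\bar\partial$-closed $(0,1)$-forms, with $\bar\partial S[f]=f$, such that:*

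*(i) $|S[f](z)|\le C_\epsilon\,\delta(z)^{-\epsilon}\|f\|_{L^\infty}$ for every $\epsilon>0$;*

*(ii) $\|S[f]\|_{C^\gamma(\overline\Omega)}\le C_\gamma\|f\|_{L^\infty}$ whenever $0<\gamma<\kappa(\Omega)$.*

*Moreover:*

*(iii) if $\kappa(\Omega)<\gamma\le1$, some bounded $\bar\partial$-closed $(0,1)$-form has no solution in $C^\gamma(\overline\Omega)$;*

*(iv) an estimate (1.1) holds if and only if $\Omega$ is of finite type.*

In contrast with [Li] and [Yu], the canonical solution cannot replace $S$.

**Theorem 1.2.** *On the smooth pseudoconvex Reinhardt domain of finite type*
$$\Omega_0=\{z\in\mathbb C^3:\ |z_1|^2|z_2|^6+|z_1|^{20}+|z_2|^{20}+|z_3|^2<1\}$$
*there is a bounded $\bar\partial$-closed $(0,1)$-form whose canonical solution is unbounded.*

The proof starts from a classical reduction: Fourier series turn $\bar\partial u=f$ into real gradient equations on the logarithmic image of $\Omega$. We integrate the equation of frequency $\alpha$ from a point where $|z^\alpha|$ is almost maximal. Adapting the projection to the norm, one monomial at a time, is in the spirit of Chakrabarti and Edholm [CE].

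The difficulty is to sum the resulting series in the sup-norm. We group the frequencies into cells with a common base point, and show that only a few cells matter at any given point. The count combines a Macbeath region with Taylor approximation of the boundary, as in the study of convex caps in [BNW]. The test forms for (iii) are variants of Stein's example in [Ke] and of those of Krantz [Kr].

Section 2 collects facts on the logarithmic image and on multipliers. Section 3 gives the formula for $S$, and Section 4 estimates its dyadic pieces. Theorem 1.1 is proved in Section 5. Section 6 contains the proof of Theorem 1.2 and states what remains open.

## 2. The logarithmic image and Fourier multipliers

### 2.1. The logarithmic image

Let $\rho\in C^\infty(\mathbb C^n)$ be a rotation invariant defining function of $\Omega$, equal to $1$ outside a large ball. Write $e^x=(e^{x_1},\dots,e^{x_n})$ and
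$$r(x)=\rho(e^x),\qquad G=\{x\in\mathbb R^n:r(x)\le0\}.$$
All derivatives of $r$ are bounded.

By invariance, $\partial\rho/\partial z_j=O(|z_j|)$. Hence the real vector $(2z_j\,\partial\rho/\partial z_j)_j$ does not vanish on $\partial\Omega$. At $z=e^x$ this vector is $\nabla r(x)$. Therefore
$$|\nabla r|\ge c\ \text{ on }\{|r|\le c\},\qquad |\partial r/\partial x_j|\le Ce^{2x_j}.\tag{2.1}$$
In particular $|r(x)|$, $\operatorname{dist}(x,\partial G)$ and $\delta(e^x)$ are comparable when one of them is small.

Let $J$ be the set of $j$ for which $\overline\Omega$ meets $\{z_j=0\}$. At a boundary point on this hyperplane the normal lies in the hyperplane, so $\Omega$ meets it too. A pseudoconvex Reinhardt domain is logarithmically convex, and is complete in each variable whose hyperplane it meets [JP, §1.11]. Thus:

- $G$ is closed and convex;
- $G$ is preserved by decreasing $x_j$ for $j\in J$;
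- every coordinate is bounded above on $G$, and those with $j\notin J$ are also bounded below.

Put
$$\Gamma=\{\alpha\in\mathbb R^n:\alpha_j\ge0\text{ for }j\in J\}.$$
For $\alpha\in\Gamma\cap\mathbb Z^n$ the monomial $z^\alpha$ is bounded and holomorphic on $\Omega$.

Until the end of Section 4 we fix $\beta\in[0,1]$ with $R(t)\le Ct^\beta$. The value $\beta=0$ is always allowed. Set
$$\ell(x,y)=\sum_j|e^{x_j}-e^{y_j}|.$$

**Lemma 2.1.** *If every point of a segment $[x,y]\subset G$ is within distance $\tau\le1/2$ of $\partial G$, then*
$$\ell(x,y)\le C\tau^\beta\big(\log(1/\tau)+|x-y|\big).$$

**Proof.** By approximation we may assume that the segment lies in the interior of $G$. Let $v=y-x$, $0<s<1$ and $\sigma=\min(s,1-s)$. The disc $\zeta\mapsto e^{x+(s+\sigma\zeta)v}$ lies in $\Omega$, and its center is within $C\tau$ of $\partial\Omega$. Hence $|\frac d{ds}e^{x+sv}|\le C\tau^\beta/\sigma$. Integrate this bound over $[\tau,1-\tau]$, and use the trivial bound $C|v|$ on the rest of $[0,1]$. $\square$

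For large $L$ let
$$B=B_L=G\cap\{x_j\ge-L\text{ for all }j\},\qquad h(\alpha)=\max_{y\in B}\alpha\cdot y.$$
This is a convex body of diameter at most $CL$. The added constraints matter only for $j\in J$.

The truncation loses very little. By (2.1), each $x\in G$ is within $Ce^{-L}$ of a point $x^\flat$ with the following property: $e^{x^\flat}$ stays in $\Omega$ when its coordinates of modulus less than $e^{-L}$ are replaced by arbitrary numbers of modulus at most $e^{-L}$. In particular the point $x^\sharp=(\max(x^\flat_j,-L))_j$ belongs to $B$. Since $\alpha\cdot x^\sharp\ge\alpha\cdot x^\flat$ for $\alpha\in\Gamma$,
$$\sup_{x\in G}\alpha\cdot x\le h(\alpha)+C|\alpha|e^{-L},\qquad\alpha\in\Gamma.\tag{2.2}$$

### 2.2. Multipliers

On the torus $\mathbb T^n$ let $D=-i\partial/\partial\theta$. If a function $m$ on $\mathbb Z^n$ is the Fourier transform of a measure on $\mathbb T^n$, let $\|m\|_M$ be the total variation of that measure. This norm is submultiplicative and bounds $m(D)$ on $L^\infty(\mathbb T^n)$.

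Projecting measures from $\mathbb R^n$ to $\mathbb T^n$ gives the following standard facts.

**(M1)** If $\chi\in C_0^\infty(\mathbb R^k)$, then $\|\chi\circ T\|_M\le C_\chi$ for every affine map $T:\mathbb R^n\to\mathbb R^k$. The constant depends only on bounds for the support and finitely many derivatives of $\chi$.

**(M2)** $\|e^{-|\alpha\cdot v+a|}\|_M\le1$ for $v\in\mathbb R^n$ and $a\in\mathbb R$, since the Poisson kernel has mass one.

**(M3)** Let $\chi$ be a fixed smooth step function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. On a set where $\alpha\cdot v+a\le N$, with $N\ge2$, the function $\chi(\alpha\cdot v+a)$ agrees with a multiplier of norm $O(\log N)$. Indeed, it is a sum of $O(\log N)$ dyadic bumps there. This applies in particular to the indicator of $\{\alpha_j\ge0\}$ in $\mathbb Z^n$.

### 2.3. A partition of the frequency space

Define the caps of $B$, and a family of norms on $\mathbb R^n$, by
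$$K(\alpha,t)=\{y\in B:\alpha\cdot y\ge h(\alpha)-t\},\qquad |\xi|_\alpha=\max_{y,y'\in K(\alpha,1)}\xi\cdot(y-y').$$
The next lemma is Hörmander's construction for slowly varying metrics [H2, §1.4], applied to these norms.

**Lemma 2.2.** *There are a locally finite smooth partition of unity $\psi_\nu\ge0$ on $\mathbb R^n$ and points $y_\nu\in B$ such that:*

*(a) $\|\psi_\nu\|_M\le C_n$;*

*(b) $y_\nu\in K(\alpha,1/4)$ for every $\alpha\in\operatorname{supp}\psi_\nu$;*

*(c) no point lies in more than $C_n$ of the sets $W_\nu=\{\alpha+\xi:\alpha\in\operatorname{supp}\psi_\nu,\ |\xi|_\alpha\le1/16\}$.*

**Proof.** Choose $y(\alpha)\in K(\alpha,0)$. By convexity,
$$K(\alpha,t)-y(\alpha)\subset t\,\big(K(\alpha,1)-y(\alpha)\big),\qquad t\ge1.\tag{2.3}$$
Suppose $|\xi|_\alpha\le1/4$. Then (2.3) gives
$$|\xi\cdot(y-y(\alpha))|\le\tfrac14\max\big(1,\,h(\alpha)-\alpha\cdot y\big),\qquad y\in B.$$
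It follows that
$$y(\alpha)\in K(\alpha+\xi,\tfrac14),\qquad K(\alpha,1)\subset K(\alpha+\xi,\tfrac32),\qquad K(\alpha+\xi,1)\subset K(\alpha,\tfrac43).$$
By (2.3) again, the norms $|\cdot|_\alpha$ and $|\cdot|_{\alpha+\xi}$ agree up to the factor $3/2$.

Let $Q(\alpha,t)=\{\alpha+\xi:|\xi|_\alpha\le t\}$. Take a maximal disjoint family of balls $Q(\alpha_\nu,1/64)$, and put $y_\nu=y(\alpha_\nu)$. Comparability of the norms shows that the balls $Q(\alpha_\nu,1/16)$ cover $\mathbb R^n$. A volume count shows that the balls $Q(\alpha_\nu,1/4)$ overlap at most $C_n$ times.

Choose nonnegative bumps equal to $1$ on $Q(\alpha_\nu,1/16)$ and supported in $Q(\alpha_\nu,1/8)$, with derivatives uniformly bounded in the norm $|\cdot|_{\alpha_\nu}$. Divide by their sum to obtain $\psi_\nu$. Then (a) follows from (M1), and (b) from the first relation above. Part (c) holds because $W_\nu\subset Q(\alpha_\nu,1/4)$. $\square$

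## 3. A solution formula

Let $f=\sum f_j\,d\bar z_j$ be $\bar\partial$-closed with $|f_j|\le1$. Its canonical solution $U^0$ is continuous in $\Omega$. In the coordinates $z=e^{x+i\theta}$ the equation reads
$$(\partial/\partial x_j-D_j)U^0=2F_j,\qquad F_j=\bar z_jf_j,\qquad|F_j|\le e^{x_j}.\tag{3.1}$$
Hence the Fourier coefficients $U^0_\alpha(x)$ extend to locally Lipschitz functions on $G$.

For $\alpha\in\Gamma\cap\mathbb Z^n$, choose $p_\alpha\in G$ with $\alpha\cdot p_\alpha\ge\sup_G\alpha\cdot x-1$, and set
$$U_\alpha(x)=U^0_\alpha(x)-e^{\alpha\cdot(x-p_\alpha)}U^0_\alpha(p_\alpha).$$
For the other $\alpha\in\mathbb Z^n$ set $U_\alpha=U^0_\alpha$. The formal series $U(x)=\sum U_\alpha(x)e^{i\alpha\cdot\theta}$ satisfies (3.1). We shall apply only finitely supported multipliers to it.

**Lemma 3.1.** *Let $x,y\in G$, and let $m$ be finitely supported in $\{\alpha\in\mathbb Z^n:\alpha\cdot(y-x)\ge-1\}$. Then*
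$$\big\|m(D)\big[U(x)-e^{(x-y)\cdot D}U(y)\big]\big\|_{L^\infty(\mathbb T^n)}\le2e\,\|m\|_M\,\ell(x,y).\tag{3.2}$$
*Moreover, $|U_\alpha|\le C$ on $G$, uniformly in $\alpha$.*

**Proof.** Let $v=y-x$. By (3.1),
$$\frac d{ds}\,m(D)e^{-sv\cdot D}U(x+sv)=2\,m(D)e^{-sv\cdot D}\sum_jv_jF_j(x+sv).$$
On the support of $m$ we have $e^{-s\alpha\cdot v}=e^se^{-s|\alpha\cdot v+1|}$. By (M2), the right side is therefore bounded by $2e\|m\|_M\sum_j|v_j|e^{x_j+sv_j}$. Integration over $[0,1]$ gives (3.2).

Since $F_j$ is only measurable, this computation is valid on almost every interior segment parallel to $v$. Slightly contracting $[x,y]$ toward an interior point of $G$ and using continuity gives the general case.

For the last assertion, take $m$ to be the indicator of one frequency $\alpha$. If $\alpha\in\Gamma$, use $y=p_\alpha$. Otherwise $\alpha_j\le-1$ for some $j\in J$. For interior $x$, take $y=x-s\mathbf e_j$, where $\mathbf e_j$ is the $j$th unit vector, and let $s\to\infty$. The term $e^{s\alpha_j}U_\alpha(y)$ tends to zero, since $U^0$ is locally bounded in $\Omega$. In both cases $\ell(x,y)\le C$. $\square$

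Take a smooth partition $1=\varphi_0+\sum_\lambda\varphi_\lambda$, where $\lambda$ runs over the sufficiently large powers of $2$. Here $\varphi_0$ has compact support, and $\varphi_\lambda(\alpha)=\varphi(\alpha/\lambda)$ is supported in $\{\lambda/2\le|\alpha|\le2\lambda\}$. For each $\lambda$ put
$$A=(n+1)\log\lambda,\qquad L=2A,$$
and let $\psi_\nu,y_\nu$ be given by Lemma 2.2 for $B=B_L$. Define
$$m_\nu=1_\Gamma\,\varphi_\lambda\psi_\nu,\qquad u_\lambda=\varphi_\lambda(D)U(x)-\sum_\nu m_\nu(D)\,e^{(x-y_\nu)\cdot D}U(y_\nu),\tag{3.3}$$
$$S[f]=\varphi_0(D)U+\sum_\lambda u_\lambda.\tag{3.4}$$

The function $u_\lambda$ differs from $\varphi_\lambda(D)U^0$ by a finite combination of monomials holomorphic on $\Omega$. So it is continuous on all of $\Omega$, and $\bar\partial u_\lambda$ is an integral of rotations of $f$ against a kernel of bounded $L^1$ norm.

By Lemma 3.1, Lemma 2.2(b) and (2.2), the Fourier coefficients of $u_\lambda$ are uniformly bounded on $G$. Thus
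$$|\bar\partial u_\lambda|\le C,\qquad|u_\lambda|\le C\lambda^n,\qquad|\nabla_xu_\lambda|\le C\lambda^{n+1}.\tag{3.5}$$
The $\bar\partial$ of the partial sums of (3.4) tends weakly to $f$. Hence $\bar\partial S[f]=f$ as soon as the series converges locally uniformly.

## 4. Estimates for the dyadic pieces

Fix $C_1$, independent of $\lambda$, such that $r(y)<-C_1A/\lambda$ implies that $G$ contains the ball of radius $2n(A+2)/\lambda$ about $y$. We call
$$\Sigma=\{y\in G:\ r(y)\ge-C_1A/\lambda\}$$
the *boundary layer*.

**Proposition 4.1.** *For every $\epsilon>0$,*
$$\|u_\lambda\|_{L^\infty(\Omega)}\le C_\epsilon\lambda^{\epsilon-\beta}.$$
*At points where $\rho\le-2C_1A/\lambda$, one also has $|u_\lambda|\le CA/\lambda$.*

Fix an integer $d\ge2$, to be chosen large in terms of $\epsilon$. In this section constants may depend on $d$. By (3.5) we may assume that $\lambda$ is large.

### 4.1. Geometry of the boundary layer

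First observe that
$$K(\alpha,A+1)\subset\Sigma\qquad\text{if }\alpha\in\Gamma,\ |\alpha|\ge\lambda/2.\tag{4.1}$$
Indeed, a point of $B\setminus\Sigma$ can be moved by $2(A+2)\alpha/(\lambda|\alpha|)$ without leaving $B$. This increases its scalar product with $\alpha$ by at least $A+2$.

Now fix $x\in B\cap\Sigma$ and put
$$x'=x-\frac{\nabla r(x)}{\lambda|\nabla r(x)|},\qquad E=\{v:\ |v|\le1,\ x'\pm v\in G\}.$$
By (2.1), $r(x')\le-c/\lambda$. So $E$ is a symmetric convex body containing a ball of radius comparable to $1/\lambda$.

The next lemma is the only place where high derivatives of the boundary are used.

**Lemma 4.2.** *Let $\Lambda=C_2\lambda^{1/d}L^2$, with $C_2$ sufficiently large. If $[x,y]\subset B\cap\Sigma$, then $y-x\in\Lambda E$.*

**Proof.** Let $v=y-x$ and $p(s)=r(x'+sv)$. Then $|p|\le CA/\lambda$ on $[0,1]$, and $|p^{(d)}|\le CL^d$ everywhere.

Let $s_0=\lambda^{-1/d}/L$, and let $P$ be the Taylor polynomial of $p$ at $0$ of degree $d-1$. We have
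$$|p(s)-P(s)|\le C\lambda^{-1}(|s|/s_0)^d.$$
Thus $|P|\le CA/\lambda$ on $[0,s_0]$. All norms on polynomials of degree less than $d$ are equivalent, so
$$|p(s)-p(0)|\le C\,\frac A\lambda\,\frac{|s|}{s_0},\qquad|s|\le s_0.$$
Since $p(0)\le-c/\lambda$, we get $p(\pm1/\Lambda)\le0$ when $C_2$ is large. Also $|v|/\Lambda\le1$. Hence $v/\Lambda\in E$. $\square$

There is a supporting hyperplane of $G$ within $CA/\lambda$ of $x'$. The normal component of any $v\in E$ is then at most $CA/\lambda$ in absolute value. So $G\cap(x+4\Lambda E)$ lies within $C\Lambda A/\lambda$ of $\partial G$. Lemma 2.1 gives
$$\ell(x,y)\le\eta:=C\Lambda L^2\lambda^{-\beta}\qquad\text{for }y\in G\cap(x+4\Lambda E),\ \ |y-x|\le\operatorname{diam}B+2.\tag{4.2}$$
Note that $\eta\ge1/\lambda$.

Call $\nu$ *near* if there is an $\alpha\in\Gamma\cap\operatorname{supp}\psi_\nu$ with $\lambda/2\le|\alpha|\le2\lambda$ and $x\in K(\alpha,A+1)$.

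**Lemma 4.3.** *There are at most $C(A\Lambda)^n$ near indices. Each of them satisfies $\ell(x,y_\nu)\le\eta$.*

**Proof.** Let $\alpha$ be as in the definition. The cap $K(\alpha,A+1)$ is convex and contains $x$. By (4.1) and Lemma 4.2, it lies in $x+\Lambda E$. It contains $y_\nu$, so (4.2) gives the second assertion.

Write $\|\xi\|_*=\max_{v\in E}\xi\cdot v$. The same inclusion gives $|\xi|_\alpha\le2\Lambda\|\xi\|_*$. Hence $W_\nu$ contains the $\|\cdot\|_*$-ball of radius $1/(32\Lambda)$ about $\alpha$.

On the other hand, $x'+E\subset G$ and (2.2) imply $\|\alpha\|_*\le CA$. All these balls therefore lie in one $\|\cdot\|_*$-ball of radius $CA$. Lemma 2.2(c) and a volume count finish the proof. $\square$

For the remaining frequencies we need a short segment from $x$ along which $\alpha\cdot y$ increases substantially. Put
$$J(x)=\{j\in J:e^{x_j}\le2\eta\}.$$

**Lemma 4.4.** *Let $\alpha\in\mathbb Z^n$ satisfy $\lambda/2\le|\alpha|\le2\lambda$, and $\alpha_j\ge0$ for $j\in J(x)$. Suppose that $\alpha\notin\Gamma$ or $x\notin K(\alpha,A+1)$. Then there is a point $y\in B\cap(x+4\Lambda E)$ with $\alpha\cdot(y-x)>A+1$.*

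**Proof.** First, some $y\in B$ satisfies this inequality. If $x\notin K(\alpha,A+1)$, this holds by definition. If $\alpha\notin\Gamma$, then $\alpha_j\le-1$ for some $j\in J\setminus J(x)$. Since $x_j\ge-\log\lambda$, the point $y=x-(A+2)\mathbf e_j$ lies in $B$ and will do.

Suppose that no such point lies in $x+4\Lambda E$. Let $x+v$ be the point where $[x,y]$ leaves $x+4\Lambda E$. Then $\alpha\cdot v\ge0$. We claim that $[x,x+v/2]\subset\Sigma$.

Otherwise there is an $s\in[0,1/2]$ with $x+sv\notin\Sigma$, and then
$$\tilde y=x+sv+w\in G,\qquad w=\frac{2(A+2)}\lambda\,\frac\alpha{|\alpha|}.$$
Both $sv$ and $w$ lie in $2\Lambda E$. We also have $\tilde y\in B$:

- for $j\in J(x)$, because $w_j\ge0$;
- for $j\in J\setminus J(x)$, because (4.2) gives $e^{x_j+sv_j}\ge\eta\ge1/\lambda$.

But $\alpha\cdot(\tilde y-x)\ge A+2$, contrary to our supposition. This proves the claim.

Lemma 4.2 now gives $v\in2\Lambda E$. This is impossible, since $v$ is on the boundary of $4\Lambda E$. $\square$

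### 4.2. Proof of Proposition 4.1

Since $\lambda^ne^{-A}=1/\lambda$, Lemma 3.1 has the following consequence. If $m$ is supported where $|\alpha|\le2\lambda$ and $\alpha\cdot(y-x)\ge A$, then
$$\|m(D)U(x)\|_{L^\infty(\mathbb T^n)}\le C\|m\|_M\big(\ell(x,y)+\lambda^{-1}\big).\tag{4.3}$$

Let $x\in B$, and define near indices as above. If $\nu$ is not near, then $\alpha\cdot(x-y_\nu)\le-A$ on the support of $m_\nu$. All such terms in (3.3) together are $O(1/\lambda)$. Hence
$$u_\lambda=\sum_{\nu\text{ near}}m_\nu(D)\big[U(x)-e^{(x-y_\nu)\cdot D}U(y_\nu)\big]+m_*(D)U(x)+O(\lambda^{-1}),\tag{4.4}$$
where $m_*=\varphi_\lambda-\sum_{\nu\text{ near}}m_\nu$. At every lattice point where $m_*\ne0$, either $\alpha\notin\Gamma$ or $x\notin K(\alpha,A+1)$.

*Case 1: $x\in B\setminus\Sigma$.* By (4.1) there are no near indices. Split $\varphi_\lambda$ into $2n$ bumps of bounded multiplier norm, each supported in a set $\{\pm\alpha_i\ge\lambda/(2n)\}$. Apply (4.3) with $y=x\pm2n(A+2)\lambda^{-1}\mathbf e_i$. This gives $|u_\lambda|\le CA/\lambda$.

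*Case 2: $x\in B\cap\Sigma$.* By (M3), $\|m_\nu\|_M\le CA^n$. Lemmas 2.2(b), 3.1 and 4.3 bound the first sum in (4.4) by $CA^{2n}\Lambda^n\eta$. We also have $\|m_*\|_M\le CA^{2n}\Lambda^n$.

From $m_*$, split off successively the parts where $\alpha_j<0$ with $j\in J(x)$. To each part apply (4.3) with $y=x-A\mathbf e_j$, for which $\ell(x,y)\le2\eta$. Call the remaining multiplier $m_{**}$. All these parts have norm at most $CA^{3n}\Lambda^n$.

Choose $v_1,\dots,v_n\in E$ with maximal absolute determinant. By Cramer's rule,
$$E\subset\Big\{\sum a_iv_i:|a_i|\le1\Big\}.\tag{4.5}$$
On $\mathbb R$ take a partition $1=\chi_-+\chi_++\sum_k\chi_k$ with the following properties:

- the $\chi_k$ are $O(A\Lambda)$ translates of one rescaled bump, with supports of length at most $1/(4n\Lambda)$;
- the $\chi_\pm$ are the corresponding step functions, supported in $\{\pm t\ge A+2\}$.

Apply this partition to each variable $\alpha\cdot v_i$. By (M1) and (M3), this splits $m_{**}$ into $O((A\Lambda)^n)$ pieces, each of norm at most $CA^{4n}\Lambda^n$.

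If a piece has a factor $\chi_\pm(\alpha\cdot v_i)$, take $y=x'\pm v_i$. Since $|\alpha\cdot(x'-x)|\le2$, we have $\alpha\cdot(y-x)\ge A$ on its support.

For any other nonzero piece, pick a lattice point where it does not vanish, and take $y$ from Lemma 4.4. By (4.5), the function $\alpha\cdot(y-x)$ varies by at most $1$ on the support of the piece. So it is again at least $A$ there.

In both situations $\ell(x,y)\le\eta$ by (4.2). Summing (4.3) over the pieces gives
$$|u_\lambda|\le CA^{5n}\Lambda^{2n}\eta\le C(\log\lambda)^{9n+4}\,\lambda^{(2n+1)/d-\beta}.$$
Now choose $d>(2n+1)/\epsilon$.

*Case 3: $x\in G\setminus B$.* Use the points $x^\flat$ and $x^\sharp$ of Section 2.1. By (3.5), replacing $x$ with $x^\flat$ changes $u_\lambda$ by $O(\lambda^{n+1}e^{-L})$.

Next apply the Cauchy–Green formula and the maximum principle on the discs $|z_j|\le e^{-L}$, successively for those $j$ with $x_j^\flat<-L$. Since $|\bar\partial u_\lambda|\le C$, we obtain
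$$\sup_\theta|u_\lambda(e^{x+i\theta})|\le\sup_\theta|u_\lambda(e^{x^\sharp+i\theta})|+C/\lambda.$$
Here $x^\sharp\in B$ and $|r(x^\sharp)-r(x)|\le Ce^{-L}$. So both assertions follow from Cases 1 and 2. They extend to the coordinate hyperplanes by continuity. $\square$

## 5. Proof of Theorem 1.1

### 5.1. Proof of (i) and (ii)

By the second assertion of Proposition 4.1, the series (3.4) converges locally uniformly. Thus $u=S[f]$ solves $\bar\partial u=f$. The construction is linear in $f$, and does not depend on $\beta$ or $d$.

For $z$ near the boundary, the terms with $\lambda\ge\delta(z)^{-2}$ have a uniformly bounded sum. Estimating the other terms by Proposition 4.1 with $\beta=0$ proves (i).

Now let $0<\gamma<\kappa(\Omega)$, and choose $\beta$ strictly between these two numbers. Then $\|u_\lambda\|_{L^\infty}\le C\lambda^{-\gamma}$, so $u$ is bounded.

Fix $p\in\partial\Omega$, and put
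$$a_j=2p_j\frac{\partial\rho}{\partial z_j}(p)\in\mathbb R,\qquad\Phi_t(z)=(e^{-ta_j}z_j)_j.$$
For $z$ near $p$ and $0\le t\le t_0$ we have $\rho(\Phi_t(z))\le\rho(z)-ct$.

By (3.5) and Bernstein's inequality on $\mathbb T^n$, we have $|\nabla_xu_\lambda|\le C\lambda^{1-\gamma}$. Hence, for $w\in\Omega$ near $p$,
$$|u(\Phi_t(w))-u(w)|\le Ct+C\sum_\lambda\min(t\lambda^{1-\gamma},\lambda^{-\gamma})\le Ct^\gamma.$$

Let $z\in\Omega$ be near $p$. The function $v_t=u\circ\Phi_t-u\circ\Phi_{2t}$ is defined on a ball of radius $c't$ about $z$. There it satisfies $|v_t|\le Ct^\gamma$ and $|\bar\partial v_t|\le C$. Fix $\sigma\in(\gamma,1)$. The interior Hölder estimate for $\bar\partial$ gives
$$|v_t(z)-v_t(z')|\le Ct^\gamma\min\big(1,(|z-z'|/t)^\sigma\big)$$
for $z,z'\in\Omega$ near $p$.

Finally, $u=u\circ\Phi_{t_0}+\sum_{k\ge1}v_{2^{-k}t_0}$, and the first term is Hölder continuous by the same interior estimate. Summation gives $|u(z)-u(z')|\le C|z-z'|^\gamma$ near $p$. Compactness and interior regularity complete the proof of (ii).

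### 5.2. Proof of (iii)

We first need a monomial of high degree that is almost maximal at a given point.

**Lemma 5.1.** *Let $t$ be small, $N=\lceil\log(1/t)\rceil$ and $\mu=t^{-1}N^{-n}$. Suppose that $a\in\Omega$ has nonzero coordinates and $\delta(a)\le t$. Then there is an $\alpha\in\Gamma\cap\mathbb Z^n$ with*
$$|\alpha|\ge\mu/2,\qquad|a^\alpha|\ge c\sup_\Omega|z^\alpha|.$$

**Proof.** Let $x=(\log|a_j|)_j$, and choose $b\in\partial G$ with $|x-b|\le Ct$. The outer unit normal $\omega$ to $G$ at $b$ belongs to $\Gamma$.

By Dirichlet's approximation theorem, there are an integer $1\le q\le N^n$ and an $\alpha\in\mathbb Z^n$ with
$$|\alpha_j-s\omega_j|\le1/N\quad\text{for all }j,\qquad s=q\mu\le1/t.$$
Then $\alpha\in\Gamma$ and $\mu/2\le|\alpha|\le2/t$.

Take $L=2\log(1/t)$ and $y\in B_L$. Since $\omega\cdot(y-b)\le0$,
$$\alpha\cdot(y-b)\le\sum_j(\alpha_j-s\omega_j)(y_j-b_j).$$
If $b_j\ge\log t$, the $j$th term is at most $CL/N\le C$. If $b_j<\log t$, then (2.1) gives $0\le s\omega_j\le Ct$. In that case $\alpha_j=0$, and the term equals $s\omega_j(b_j-y_j)\le CtL$.

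Together with (2.2) and $|x-b|\le Ct$, this proves $\sup_{y\in G}\alpha\cdot(y-x)\le C$. $\square$

Suppose that every bounded $\bar\partial$-closed form has a solution in $C^\gamma(\overline\Omega)$. By the open mapping theorem, solutions can be chosen with $\|u\|_{C^\gamma}\le C\|f\|_{L^\infty}$.

Let $g:\mathbb D\to\Omega$ be holomorphic with $\delta(g(0))<t$. After slightly shrinking and translating the disc, we may assume that $a=g(0)$ has nonzero coordinates. Take $\alpha$ from Lemma 5.1 and put $H=z^\alpha/\sup_\Omega|z^\alpha|$. By the Schwarz lemma, $|H\circ g|\ge c/2$ on a disc $\mathbb D'$ of fixed radius about $0$.

Let $u$ be a solution for $f=H\,d\bar z_j$ with $\|u\|_{C^\gamma}\le C$. Since $u-\bar z_jH$ is holomorphic, the Fourier component of $u$ of frequency $\alpha-\mathbf e_j$ is
$$(|z_j|^2+k)\,H/z_j$$
for some constant $k$. Hölder continuity bounds this component by $C\mu^{-\gamma}$. Therefore, at the points of $\mathbb D'$ where $g_j\ne0$,
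$$\Big|\,|g_j|+\frac{\operatorname{Re}k}{|g_j|}\Big|\le C\mu^{-\gamma}.$$

If $\operatorname{Re}k\ge0$, this bounds $|g_j|$ itself. If $\operatorname{Re}k<0$, the function $s+\operatorname{Re}k/s$ has derivative at least $1$ for $s>0$. In either case the oscillation of $|g_j|$ on $\mathbb D'$ is at most $C\mu^{-\gamma}$.

Rotate $g_j$ so that $g_j(0)>0$. Then $\operatorname{Re}(g_j-g_j(0))\le C\mu^{-\gamma}$ on $\mathbb D'$, and the Borel–Carathéodory inequality gives $|g_j'(0)|\le C\mu^{-\gamma}$. This holds for every $j$, so
$$R(t/2)\le Ct^\gamma\big(\log(1/t)\big)^{n\gamma}.$$
Hence $\gamma\le\kappa(\Omega)$, which proves (iii).

### 5.3. Proof of (iv)

By (ii) and (iii), it remains to see that $\kappa(\Omega)>0$ exactly when $\Omega$ is of finite type.

Cho [Ch], using Catlin's weights [Ca], proved the following. Near a point of finite type of a smoothly bounded pseudoconvex domain, the Kobayashi length of a vector $X$ at $z$ is at least $c\,\delta(z)^{-\epsilon}|X|$, for some $c,\epsilon>0$. By compactness, finite type implies $\kappa(\Omega)>0$.

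Conversely, let $g$ be a holomorphic curve of multiplicity $k$ through $p\in\partial\Omega$, with $\rho(g(\zeta))=O(|\zeta|^N)$. Let $\mathbf n$ be the outer normal at $p$. For small $s$ the disc
$$\zeta\mapsto g(s(1+\zeta))-Cs^N\mathbf n$$
lies in $\Omega$. Its center has boundary distance $O(s^N)$, and its derivative there is comparable to $s^k$. Hence $\kappa(\Omega)\le k/N$. At a point of infinite type this ratio can be made arbitrarily small.

The proof of Theorem 1.1 is complete. $\square$

## 6. Remarks

### 6.1. The canonical solution

**Proof of Theorem 1.2.** The defining polynomial of $\Omega_0$ is plurisubharmonic and has positive radial derivative on the boundary. A bounded domain with real analytic boundary is of finite type [DF].

Let $f_k=z_1z_2z_3^k\,d\bar z_1$. On $\Omega_0$,
$$|z_1z_2|^6\le|z_1|^2|z_2|^6\le1-|z_3|^2,$$
so $\|f_k\|_{L^\infty}\le Ck^{-1/6}$.

By orthogonality of the monomials, the canonical solution is $u_k=(|z_1|^2-c_k)z_2z_3^k$, where
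$$c_k=\frac{\int t_1t_2(1-P)^{k+1}\,dt}{\int t_2(1-P)^{k+1}\,dt},\qquad P=t_1t_2^3+t_1^{10}+t_2^{10}.$$
Both integrals are over $\{t_1,t_2>0,\ P<1\}$.

The denominator is at most
$$\int_0^\infty\!\!\int_0^\infty t_2\,e^{-kt_1t_2^3-kt_1^{10}}\,dt_2\,dt_1=Ck^{-7/10}.$$
On the rectangle $t_1\le k^{-1/10}$, $t_2\le k^{-3/10}$ we have $P\le3/k$. So the numerator is at least $ck^{-8/10}$ for large $k$, and $c_k\ge ck^{-1/10}$.

At a point with $z_1=0$, $|z_2|^{20}=1/k$ and $|z_3|^2=1-2/k$, we get $|u_k|\ge ck^{-3/20}$. Therefore
$$\frac{\|u_k\|_{L^\infty}}{\|f_k\|_{L^\infty}}\ge ck^{1/60}\longrightarrow\infty.$$
The canonical solution operator is continuous in $L^2$. By the closed graph theorem, it maps some bounded $\bar\partial$-closed form to an unbounded function. $\square$

### 6.2. An explicit exponent

For the domain (1.2) one has $\kappa=1/6$. Indeed, the map $F=(z_1^3,z_2^3,z_1z_2,z_3)$ sends the domain into the unit ball. If $\delta(g(0))\le t$, the Schwarz lemma shows that $F\circ g$ has oscillation $O(t^{1/2})$ on $\frac12\mathbb D$. Hence $|g'(0)|\le Ct^{1/6}$.

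The line $\zeta\mapsto(\zeta,0,1)$ has order of contact six, which gives the reverse inequality. So on this domain, bounded data have a solution in $C^\gamma$ for every $\gamma<1/6$, and no exponent above $1/6$ is possible.

### 6.3. What is not proved

Theorem 1.1 does not decide the endpoint $\gamma=\kappa(\Omega)$. When $\kappa(\Omega)=0$, it gives the growth bound (i) but does not decide whether bounded solutions exist. The argument treats only $(0,1)$-forms and uses the full torus action. It does not characterize the general finite type domains on which (1.1) holds.
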